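\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lmm}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{notation}[thm]{Notation}
\newtheorem{construction}[thm]{Construction}

\newcommand{\Dc}{\mathcal{D}}
\newcommand{\Oc}{\mathcal{O}}
\newcommand{\Fc}{\mathcal{F}}
\newcommand{\Vc}{\mathcal{V}}
\newcommand{\mf}{\mathfrak{m}}
\newcommand{\Xf}{\mathfrak{X}}
\newcommand{\Yf}{\mathfrak{Y}}
\newcommand{\Tf}{\mathfrak{T}}
\newcommand{\Nf}{\mathfrak{N}}
\newcommand{\Qf}{\mathfrak{Q}}
\newcommand{\Ab}{\mathbb{A}}
\newcommand{\Bb}{\mathbb{B}}
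\newcommand{\Db}{\mathbb{D}}
\newcommand{\gm}{\mathbb{G}_{\mathrm{m}}}
\newcommand{\spe}{\mathrm{sp}}
\newcommand{\an}{\mathrm{an}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\Av}{\mathrm{Av}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\iHom}{\underline{\mathrm{Hom}}}
\newcommand{\muhom}{\mu\mathrm{hom}}
\newcommand{\Perv}{\mathrm{Perv}}
\newcommand{\Rep}{\mathrm{Rep}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\tube}[1]{\mathopen{]}#1\mathclose{[}}

\title{\'Etale microlocalization, contact transformations and Galois representations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct a microlocalization functor for constructible \'etale sheaves on a smooth variety $X$ of dimension $n$ and characteristic $p>0$. For $p$ odd, we show that the resulting microlocal categories are invariant under \'etale local contact transformations, and we determine them at the generic point of any $n$-dimensional cone $C\subset T^*X$ other than the zero section. There, microlocal perverse sheaves are the Galois representations of the local field at infinity of $C$ whose refined Swan conductor is the Liouville form. The dimension of the representation is the multiplicity of $C$ in the characteristic cycle. For curves, this is Laumon's local Fourier transform.
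\end{abstract}
\maketitle
\tableofcontents

\section*{Introduction}

Microlocal analysis goes back to M.~Sato (see \cite{SKK73}), and was developed for sheaves by M.~Kashiwara and P.~Schapira in \cite{KS90}. On a complex manifold, their theory rests on three facts. Sheaves can be localized on the cotangent bundle, and the morphisms between the localizations are computed by the functor $\muhom$. The localized categories are invariant under contact transformations. Along the smooth part of its singular support, a perverse sheaf is a twisted local system, whose rank is the multiplicity of its characteristic cycle.

For \'etale sheaves in characteristic $p>0$, the singular support $SS$ was constructed by A.~Beilinson (\cite{Bei16}) and the characteristic cycle $CC$ by T.~Saito (\cite{Sai17}). Following \cite{Sai26}, Saito, J.~Xiong and E.~Yang recently proved in \cite{SXY26} that $\muhom(F,F)$ recovers $SS(F)$ and the class of $CC(F)$. Our purpose is to prove the \'etale analogues of the three facts above. Wild ramification stands in the way of a direct translation. Singular supports need not be Lagrangian, and vanishing cycles depend on the test function (\cite{Zho23}). Moreover, $\muhom$ is built from the nearby cycles of a $\gm$-equivariant function, and these only carry tame monodromy (\cite{Ver83,CP22}).

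Our starting point is to stay on the generic fibre instead of taking nearby cycles. An analogy with harmonic analysis explains why this helps. Over $\mathbb{R}$, a cut-off in both position and frequency is only approximately a projector. Over a non-archimedean local field, the Fourier transform of the characteristic function of a ball is a multiple of another such function, and cut-offs are exact projectors. Let $K$ be the completed algebraic closure of $k((\hbar))$. Let $(T^*X)_\eta$ be the rigid space of integral points of $T^*X$ over $K$, with its specialization map $\spe$ to $T^*X$. To a constructible complex $F$ on $X$ we attach the complex on $(T^*X)_\eta$ with stalks
\[
(\mu F)_{(x,\xi)}=R\Gamma_c\Bigl(\{x':|x-x'|\le|\hbar|\},\ \mathcal{L}_\psi\bigl(\langle\xi,x-x'\rangle/\hbar\bigr)\otimes F\Bigr)[2n].
\]

\begin{thmA}
For $F,G\in D^b_c(X)$ we have $\spe_*\iHom(\mu F,\mu G)\simeq\muhom(F,G)$.
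\end{thmA}

Thus $\muhom$ is the sheaf of morphisms in an \'etale sheaf of categories $\Dc^c_X$ on $T^*X$. Its objects are the complexes which are locally direct summands of some $\mu F$.

\begin{thmB}
Assume that $p$ is odd. Let $T^*X\xleftarrow{\alpha}U\xrightarrow{\beta}T^*Y$ be a contact transformation, with $\alpha$ and $\beta$ \'etale. \'Etale locally on $U$, there is an equivalence $\alpha^*\Dc^c_X\simeq\beta^*\Dc^c_Y$, compatible with supports and with $\muhom$.
\end{thmB}

Our main result describes the microlocal category at the generic point of an irreducible closed cone $C\subset T^*X$ of dimension $n=\dim X$, not contained in the zero section. Let $\Perv^\mu(C)$ be the idempotent completion of the category whose objects are the perverse sheaves on $X$ and whose morphisms are given by $H^0(\Spec k(C),\muhom(F,G))$. Let $E$ be the completion of $k(C)$ along the divisor at infinity of $C$. Its residue field is imperfect if $n>1$. Let $G_E\supset P_E$ be its Galois group and wild inertia group. The Liouville form $\lambda$ restricts to a differential form on $E$. If this form is nonzero, let $\Rep_\lambda(E)$ be the category of representations of $G_E$ of logarithmic slope $1$ and refined Swan conductor $\lambda|_C$. If it is zero, that is, if $C$ is Lagrangian, let $\Rep_\lambda(E)$ consist of the representations with logarithmic slopes $<1$. See Definition \ref{def:type} for a direct description.

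\begin{thmC}
Assume that $p$ is odd. There is an exact functor $\mu_C:\Perv(X)\to\Rep_\lambda(E)$, depending on the choice of a phase function, such that:
\begin{enumerate}
\item $\dim\mu_C(F)$ is the multiplicity of $C$ in $CC(F)$;
\item the stalk of $\muhom(F,G)$ at the geometric generic point of $C$ is $\Hom_{P_E}(\mu_CF,\mu_CG)$;
\item $\mu_C$ induces an equivalence $\Perv^\mu(C)\simeq\Rep_\lambda(E)$.
\end{enumerate}
\end{thmC}

We also show that $\mu_C(F)$ is the generic stalk of a local system, which exists near every smooth point of $SS(F)$ lying on $C$ outside the zero section (Theorem \ref{thm:lisse}).

\subsection*{Applications and related works}
If $X$ is a curve and $C$ is a cotangent fibre, $\mu_C$ is the local Fourier transform of the vanishing cycles. The category $\Rep_\lambda(E)$ is then the category of representations with slopes $<1$ which is the target of G.~Laumon's equivalence \cite[2.4.3]{Lau87}. Theorem C extends this to all dimensions and to non-Lagrangian cones. It lifts the coefficients of $CC$ to Galois representations, and it answers the question of T.~Zhou \cite[\S1]{Zho23} on the existence of microstalks in characteristic $p$. It also shows that $\Perv^\mu(C)$ only depends on the cone $C$ with its $1$-form, and it gives the rank of $\muhom$ (Corollary \ref{cor:rank}). The model case of Theorem B is the Radon transform, studied by J.-L.~Brylinski \cite{Bry86} and used in \cite{Bei16,Zho23}.

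Several ideas are borrowed. The functor $\mu$ is a non-archimedean counterpart of the microlocalization of ind-sheaves of \cite{KSIW06}, whose kernel is also built from the Liouville form. The computations of \S\ref{sec:canonical} follow the calculus of Fourier integral operators \cite{Hor71}. Exact cut-offs appear in the $p$-adic symbolic calculus of S.~Haran \cite{Har93}, and the Fourier transform of sheaves on rigid spaces was studied by L.~Ramero \cite{Ram98}. The use of dilatations of the diagonal to measure ramification is due to A.~Abbes and Saito \cite{AS09,Sai09,AS11}. D.-C.~Cisinski and M.~Pippi present \cite{CP22} as a step towards microlocal methods for both $\ell$-adic and motivic sheaves. We only treat \'etale sheaves with coefficients in a finite field.

\subsection*{Outline of the paper}
\begin{itemize}
\item Section \ref{sec:rigid} collects what we need from Huber's theory and proves a principle of non-stationary phase.
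\item Section \ref{sec:review} recalls $\muhom$ in rigid analytic terms.
\item Section \ref{sec:micro} constructs the microlocal categories and proves Theorem A.
\item Section \ref{sec:canonical} quantizes the canonical transformations given by a generating function.
\item Section \ref{sec:contact} deduces Theorem B.
\item Section \ref{sec:galois} proves Theorem C. A lemma on local fields is deferred to Appendix \ref{app}.
\end{itemize}

\subsection*{Notation}
\begin{itemize}
\item $k$ is algebraically closed of characteristic $p>0$. Varieties are separated of finite type over $k$. The varieties $X$ and $Y$ are smooth of pure dimension $n\geq1$, and $\lambda_X$ is the Liouville form on $T^*X$.
\item $\Lambda$ is a finite field of characteristic $\ell\neq p$ with a nontrivial character $\psi:\mathbb{F}_p\to\Lambda^\times$. We trivialize Tate twists and write $e(g)$ for the Artin--Schreier sheaf $\mathcal{L}_\psi(g)$.
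\item $D(-)$ is the derived $\infty$-category of \'etale sheaves of $\Lambda$-modules. Functors are derived, and $\Db$ is Verdier duality. For $\Sigma$ locally closed, $\Lambda_\Sigma$ is the constant sheaf on $\Sigma$ extended by zero.
\item $\Oc$ is the ring of integers of $K$, with maximal ideal $\mf$. The closed unit disc is denoted by $\Bb$.
\end{itemize}

\section{\'Etale sheaves on rigid generic fibres}\label{sec:rigid}

A \emph{model} is a separated flat formal $\Oc$-scheme $\Xf$, topologically of finite type. It has a special fibre $\Xf_s$ over $k$, an adic generic fibre $\Xf_\eta$, and a morphism of \'etale topoi $\spe:\Xf_\eta\to\Xf_s$. For $A\in D(\Xf_s)$ we put $A_\eta=\spe^*A$. For $\Sigma\subset\Xf_s$ we put $\tube{\Sigma}=\spe^{-1}(\Sigma)$; this is closed in $\Xf_\eta$ if $\Sigma$ is closed. If $g$ is a function on $\Xf$ with reduction $\bar g$, then $e(g)\simeq e(\bar g)_\eta$.

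A variety $V$ has the model $\hat V$ obtained by completing $V\otimes\Oc$. Its generic fibre $V_\eta$ is open in the analytification $V^{\an}$ of $V\otimes K$. For $F\in D^b_c(V)$, we write $F^{\an}$ for the analytification of $F$, and also for its restriction to $V_\eta$. It should not be confused with $F_\eta$.

We use the following results. They hold over any complete algebraically closed non-archimedean field of characteristic $p$.
\begin{itemize}
\item (\textbf{Six functors}) The functors $f_!$ satisfy base change and the projection formula. If $f$ is smooth of relative dimension $d$, then $f^!\simeq f^*[2d]$. See \cite[Chapters 5 and 7]{Hub96}, and \cite[\S9]{Zav24} for unbounded complexes. On algebraic constructible complexes, analytification commutes with $f_!$ and $\iHom$ (\cite[5.7.2, 3.8.1]{Hub96}).
\item (\textbf{Constructibility}) A bounded complex on $\Xf_\eta$ is \emph{constructible} if its cohomology sheaves are finite locally constant along a finite partition into constructible locally closed subsets. Examples are $e(g)$, and $A_\eta$ for $A$ constructible. Constructibility is preserved by $f^*$, by $\otimes$, and by $f_!$ for $f$ smooth, separated and quasi-compact (\cite[6.2.2]{Hub96}). Every nonempty constructible subset contains a $K$-point (\cite[\S4]{Hub93}). Hence a constructible complex vanishes if its stalks at $K$-points do.
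\item (\textbf{Nearby cycles}) If $\Xf$ is the completion of a scheme of finite type, and $G$ is a constructible complex on the generic fibre of that scheme, then $\spe_*G^{\an}$ is the complex of nearby cycles $\Psi G$ (\cite[3.5.13]{Hub96}). In particular $\spe_*\Lambda\simeq\Lambda$ if $\Xf$ is smooth.
\item (\textbf{Proper base change for $\spe$}) We have $\spe_*f_{\eta!}\simeq f_{s!}\spe_*$ on all complexes, if $f$ is an open immersion or the completion of a separated morphism of schemes of finite type. See \cite[3.5.11(ii)]{Hub96} and \cite[\S2.4.3]{GW17}.
\end{itemize}
Apply the last item to the complement of a closed point $x\in\Xf_s$. We get
\begin{equation}\label{eq:tube}
R\Gamma_c(\Xf_\eta,\Lambda_{\tube{x}}\otimes M)\simeq R\Gamma(\tube{x},M)\simeq(\spe_*M)_x .
\end{equation}
In particular $R\Gamma(\tube{x},\Lambda)\simeq\Lambda$ if $\Xf$ is smooth.

\begin{lmm}\label{lem:kunneth}
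Let $F\in D^b_c(X)$, let $\Yf$ be a model and let $M\in D(\Yf_\eta)$. On $\Yf_\eta\times X_\eta$ we have $M\boxtimes\Db F^{\an}\simeq\iHom(\pr_2^*F^{\an},\pr_1^!M)$.
\end{lmm}
\begin{proof}
For $\Yf=\hat X$ and $M=F^{\an}$, this is the analytification of \cite[III, (3.1.1)]{SGA5}. In any six functor formalism, this special case says that $F^{\an}$ has an adjoint in the $2$-category of kernels, and this implies the general case. See \cite[\S IV.2.3]{FS21} and \cite[\S4.4]{HM24}.
\end{proof}

The next statement is known in motivic form (\cite[\S3.1]{AGV22}). We give a direct proof.

\begin{prop}\label{prop:smooth}
Let $f:\Xf\to\Yf$ be a smooth morphism of models. Then $f_{\eta!}(A_\eta)\simeq(f_{s!}A)_\eta$, naturally in $A\in D(\Xf_s)$, and $\spe_*f_\eta^*\simeq f_s^*\spe_*$.
\end{prop}
\begin{proof}
We may assume that $f$ has pure relative dimension $d$, so that $f_\sharp=f_![2d]$ is left adjoint to $f^*$. The isomorphism $f_\eta^*\spe^*\simeq\spe^*f_s^*$ induces a map $\theta_f:f_{\eta\sharp}\spe^*\to\spe^*f_{s\sharp}$. These maps are compatible with composition and with base change. If $f$ is \'etale, $\theta_f$ is invertible by the definition of $\spe$.

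Both sides commute with colimits. The category $D(\Xf_s)$ is generated by the objects $g_!\Lambda$ with $g$ \'etale of affine source, and such a $g$ lifts to an \'etale morphism of models. Replacing $f$ by $f\circ g$, we may assume that $A=\Lambda$. Both sides are then constructible, so we may assume that $\Yf=\operatorname{Spf}\Oc$. In this case $\theta_f$ is dual to the isomorphism $R\Gamma(\Xf_s,\Lambda)\to R\Gamma(\Xf_\eta,\Lambda)$. The second assertion follows by passing to right adjoints.
\end{proof}

\begin{prop}[Non-stationary phase]\label{prop:nonstat}
Let $h:\Xf\to\Yf$ be a smooth morphism of models, $g$ a function on $\Xf$, and $0\neq\epsilon\in\mf$. If the relative differential of $\bar g$ vanishes nowhere, then $h_{\eta!}(A_\eta\otimes e(g/\epsilon))=0$ for every $A\in D(\Xf_s)$.
\end{prop}
\begin{proof}
The morphism $(h,g):\Xf\to\Yf\times\hat\Ab^1$ is smooth. By Proposition \ref{prop:smooth} and the projection formula, we may assume that $\Xf=\Yf\times\hat\Ab^1$ and that $g$ is the coordinate $s$. Put $M=A_\eta\otimes e(s/\epsilon)$. Consider the two morphisms $m,q:\Xf\times\hat\Ab^1\to\Xf$ over $\Yf$ which send $(s,w)$ to $s+\epsilon w$ and to $s$. They have the same reduction, so $m^*M\simeq q^*M\otimes e(w)$. By Proposition \ref{prop:smooth}, $m_!m^*M\simeq M[-2]$, whereas
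\[
q_!m^*M\simeq M\otimes R\Gamma_c(\Ab^1,\mathcal{L}_\psi)=0.
\]
Since $h\circ m=h\circ q$, we get $h_!M=0$.
\end{proof}

\section{Review of specialization and \texorpdfstring{$\muhom$}{muhom}}\label{sec:review}

\begin{construction}
Let $\Tf_X$ be the model obtained from the deformation of $X\times X$ to the normal cone of the diagonal, with parameter $\hbar$. Its points with values in a flat formal $\Oc$-scheme are the pairs $(x,x')$ of points of $X$ which are congruent modulo $\hbar$. It is a groupoid over $\hat X$, with smooth projections and smooth composition. Its special fibre is $TX$, on which composition is addition. In \'etale coordinates $z$, the tangent vector attached to $(x,x')$ is the reduction of
\[
v=(z(x)-z(x'))/\hbar .
\]
If $g$ is a function on $X$, then $(g(x)-g(x'))/\hbar$ is a function on $\Tf_X$ with reduction $\langle dg,v\rangle$. The generic fibre $R_X$ of $\Tf_X$ is the quasi-compact open subspace $\{|x-x'|\le|\hbar|\}$ of $(X\times X)_\eta$.
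\end{construction}

\begin{defn}
Let $F,G\in D^b_c(X)$. Put $\nu(F,G)=\spe_*\bigl((G\boxtimes\Db F)^{\an}|_{R_X}\bigr)\in D^b_c(TX)$. With the projections from $T^*X\times_XTX$, put
\[
\muhom(F,G)=\pr_{1!}\bigl(e(-\langle\xi,v\rangle)\otimes\pr_2^*\nu(F,G)\bigr)\in D^b_c(T^*X).
\]
\end{defn}

By the comparison with nearby cycles, $\nu(F,G)$ is the Verdier specialization \cite{Ver83} of $\iHom(\pr_2^*F,\pr_1^!G)$ along the diagonal. Hence $\muhom(F,F)$ is the complex studied in \cite{Sai26,SXY26}, up to the antipodal map.

\begin{thm}[{\cite[\S3.3]{SXY26}}]\label{thm:SXY}
The support of $\muhom(F,F)$ is $SS(F)$.
\end{thm}

We also recall that $SS(F)$ has pure dimension $n$ (\cite{Bei16}).

\section{Microlocalization over \texorpdfstring{$(T^*X)_\eta$}{the generic fibre}}\label{sec:micro}

\subsection*{The functor \texorpdfstring{$\mu$}{mu}}
Let $\Qf=\widehat{T^*X}\times_{\hat X}\Tf_X$. Its points are the triples $(\xi,x,x')$ with $\xi$ a covector at $x$. Let $q$ and $r$ be the projections to $\xi$ and to $x'$. The sheaf $e(\langle\xi,v\rangle)$ on $\Qf_s=T^*X\times_XTX$, and its pull-back to $\Qf_\eta$, are both denoted by $e$.

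\begin{defn}
The \emph{microlocalization} of $M\in D(X_\eta)$ is
\[
\mu M=q_!(e\otimes r^*M)[2n]\in D((T^*X)_\eta).
\]
For $F\in D^b_c(X)$ we write $\mu F$ for $\mu(F^{\an})$.
\end{defn}

\begin{lmm}\label{lem:disc}
Let $\alpha:X\to T^*X$ be a $1$-form. Let $L$ be a complete algebraically closed extension of $K$ and $c\in X(\Oc_L)$. Let $\Bb_c$ be the fibre of $R_X$ over $c$, a closed unit polydisc with coordinate $w=(z-z(c))/\hbar$. Then, for $M\in D(X_\eta)$,
\[
(\alpha^*\mu M)|_{\Bb_c}\simeq e(\langle\alpha(c),w\rangle)\otimes R\Gamma_c\bigl(\Bb_c,\ e(-\langle\alpha(c),w\rangle)\otimes M\bigr)[2n].
\]
\end{lmm}
\begin{proof}
Since $R_X$ is an equivalence relation, its pull-back to $\Bb_c$ is $\Bb_c\times\Bb_c$. There $e$ becomes $e(\langle\alpha(c),w-w'\rangle)$. Apply base change.
\end{proof}

\begin{thm}\label{thm:A}
For $F,G\in D^b_c(X)$ there is a natural isomorphism
\[
\spe_*\iHom(\mu F,\mu G)\simeq\muhom(F,G).
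\]
For $U\subset T^*X$ open, $\mu F$ vanishes on $U_\eta$ if and only if $U\cap SS(F)=\emptyset$.
\end{thm}
\begin{proof}
We drop the superscripts $\an$. The map $(q,r):\Qf_\eta\to(T^*X)_\eta\times X_\eta$ is an open immersion. By adjunction and Lemma \ref{lem:kunneth},
\begin{equation}\label{eq:A1}
\iHom(\mu F,\mu G)\simeq q_*\bigl(e^{-1}\otimes q^*\mu G\otimes r^*\Db F\bigr)[-2n].
\end{equation}
Consider the model $\Qf\times_{\hat X}\Tf_X$, with points $(\xi,x,x'',x')$. Let $v_1$ and $v_2$ be the tangent vectors attached to $(x,x'')$ and $(x'',x')$. Let $m$ be the projection to $(\xi,x,x')\in\Qf$, and $m'$ the projection to $(x'',x')\in\Tf_X$. Both are smooth. By base change and the projection formula,
\[
q^*\mu G\otimes r^*\Db F\simeq m_!\bigl(e(\langle\xi,v_1\rangle)\otimes m'^*(G\boxtimes\Db F)\bigr)[2n].
\]
The functor $\spe_*$ commutes with $m_!$ by proper base change, and with $m'^*$ by Proposition \ref{prop:smooth}. On the special fibre, $m$ is given by $v=v_1+v_2$. Therefore
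\begin{align*}
\spe_*(q^*\mu G\otimes r^*\Db F)&\simeq m_{s!}\bigl(e(\langle\xi,v-v_2\rangle)\otimes m_s'^*\nu(F,G)\bigr)[2n]\\
&\simeq e\otimes q_s^*\muhom(F,G)[2n].
\end{align*}
Applying $\spe_*$ to \eqref{eq:A1}, we find $q_{s*}q_s^*\muhom(F,G)$. This is $\muhom(F,G)$, because $q_s$ is a vector bundle.

Finally, $\mu F$ vanishes on $U_\eta$ if and only if $\spe_*\iHom(\mu F,\mu F)$ vanishes on $U$, as one sees by considering the identity of $\mu F$. We conclude by Theorem \ref{thm:SXY}.
\end{proof}

\subsection*{The microlocal categories}
Let $\alpha:U\to T^*X$ be an \'etale morphism of varieties, and let $x:U\to X$ be the induced smooth morphism.

\begin{construction}
We define two endofunctors of $D(U_\eta)$. The first one averages over infinitesimal neighbourhoods in the fibres of $x$. With the projections from $(U\times_XU)_\eta$ and the diagonal $\Delta\subset U\times_XU$, it is
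\[
\Av_xM=\pr_{1!}(\Lambda_{\tube{\Delta}}\otimes\pr_2^*M).
\]
Restriction to the diagonal of $(U\times_XU)_\eta$ gives a map $\epsilon:\Av_x\to\mathrm{id}$.

For the second one, let $\Nf=\hat U\times_{\hat X}\Tf_X\times_{\hat X}\hat U$. Its generic fibre is open in $(U\times U)_\eta$. Its special fibre consists of the triples $(u,v,u')$ with $u,u'$ over the same point of $X$ and $v$ a tangent vector there. Let $\Xi\subset\Nf_\eta$ be the tube $\tube{\{u=u'\}}$. This is an equivalence relation on $U_\eta$. Put
\[
\Pi_\alpha M=\pr_{1!}\bigl(\Lambda_\Xi\otimes e(\langle\alpha(u),v\rangle)\otimes\pr_2^*M\bigr)[2n].
\]
The closed subspace $(U\times_XU)_\eta\subset\Nf_\eta$ is the pull-back of the diagonal $X_\eta\subset R_X$. It meets $\Xi$ in $\tube{\Delta}$, and $v=0$ on it. The cycle class $\Lambda_{X_\eta}\to\Lambda_{R_X}[2n]$ therefore gives a map $\kappa:\Av_x\to\Pi_\alpha$.
\end{construction}

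\begin{lmm}\label{lem:proj}
\begin{enumerate}
\item The functors $\Av_x$ and $\Pi_\alpha$, and the maps $\epsilon$ and $\kappa$, commute with \'etale restriction in $U$ and with $A_\eta\otimes-$ for $A\in D(U)$.
\item We have $x_!\Av_x\simeq x_!$, $\Av_xx^*\simeq x^*$ and $\Pi_\alpha x^*\simeq\alpha^*\mu$.
\item The map $\epsilon$ is invertible on the essential images of $\Av_x$ and of $\Pi_\alpha$. The map $\kappa$ is invertible on the essential image of $\Pi_\alpha$.
\end{enumerate}
\end{lmm}
\begin{proof}
(1) The two pull-backs of $A$ agree on the locus $u=u'$. If $g:U'\to U$ is \'etale, then $\mathrm{id}\times g$ maps the diagonal of $U'$ isomorphically onto the graph of $g$. By Proposition \ref{prop:smooth}, $(\mathrm{id}\times g)_!$ carries the kernels for $U'$ to the pull-backs of the kernels for $U$.

(2) Apply Proposition \ref{prop:smooth} to the two projections $U\times_XU\to U$, and to $\Nf\to\hat U\times_{\hat X}\Tf_X$. Each of them maps the locus $u=u'$ of the special fibre isomorphically onto the target.

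(3) The kernels of $\Av_x$ and $\Av_x\Av_x$ on $(U\times_XU)_\eta$ are constructible. So are the kernels of $\Pi_\alpha$, $\Av_x\Pi_\alpha$ and $\Pi_\alpha\Pi_\alpha$ on $(U\times U)_\eta$. It thus suffices to compare stalks at a $K$-point $(u,u'')$. The first two kernels vanish outside $\tube{\Delta}$, and the last three outside $\Xi$, so we take $(u,u'')$ in these sets.

Complete \'etale coordinates on $X$ to \'etale coordinates on $U$. The fibre of $\Xi$ over $u$ becomes $\Bb^n\times\tube{0}$, where $\tube{0}\subset\Bb^n$, and the fibre of $\tube{\Delta}$ becomes $\{0\}\times\tube{0}$. The sheaf $e(\langle\alpha,v\rangle)$ is multiplicative on the groupoid $\Xi$. So, up to a shift and a constant factor of rank one, the maps to be considered are the restriction $R\Gamma(\tube{0},\Lambda)\to\Lambda$ and the Gysin map
\[
R\Gamma(\tube{0},\Lambda)\to R\Gamma_c(\Bb^n\times\tube{0},\Lambda)[2n].
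\]
Both are invertible, by \eqref{eq:tube} and Poincar\'e duality on $\Bb^n$.
\end{proof}

\begin{defn}
Let $\Dc_X(U)\subset D(U_\eta)$ be the full subcategory of those $M$ for which $\epsilon_M$ and $\kappa_M$ are invertible. Let $\Dc^c_X(U)$ be the full subcategory of the objects which are, \'etale locally on $U$, direct summands of $\alpha^*\mu F$ for some $F\in D^b_c(X)$.
\end{defn}

By Lemma \ref{lem:proj}, $\Dc_X(U)$ is the essential image of $\Pi_\alpha$, and $\Av_x\simeq\mathrm{id}\simeq\Pi_\alpha$ naturally on it. It contains every $\alpha^*\mu M$ and is stable under $A_\eta\otimes-$. Both conditions in the definition are local. Hence $\Dc^c_X\subset\Dc_X$ are \'etale sheaves of $\infty$-categories on $T^*X$.

\section{Functorial behaviour under canonical transformations}\label{sec:canonical}

\begin{defn}
Let $(x,y):\Gamma\to X\times Y$ be an \'etale morphism of varieties and $S$ a function on $\Gamma$. Define
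\[
\alpha=-d_xS:\Gamma\to T^*X,\qquad\beta=d_yS:\Gamma\to T^*Y,
\]
so that $dS=\beta^*\lambda_Y-\alpha^*\lambda_X$. We call $S$ a \emph{generating function} from $X$ to $Y$ if its mixed Hessian is invertible. This holds if and only if $\alpha$ is \'etale, and also if and only if $\beta$ is \'etale. In this case $-S$ is a generating function from $Y$ to $X$, with the roles of $\alpha$ and $\beta$ exchanged. We define endofunctors of $D(\Gamma_\eta)$ by
\[
\Phi_SM=\Av_y(e(S/\hbar)\otimes M)[n],\qquad\Phi_{-S}M=\Av_x(e(-S/\hbar)\otimes M)[n].
\]
\end{defn}

We fix a generating function $S$ throughout this section. Since $\Gamma$ is \'etale over $X\times Y$, the following holds for $0\neq\delta\in\mf$. If $\gamma$ is a point of $\hat\Gamma$, every point of $\hat X\times\hat Y$ congruent to its image modulo $\delta$ lifts uniquely to a point congruent to $\gamma$ modulo $\mf$. This lift is congruent to $\gamma$ modulo $\delta$.

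\subsection*{Inversion}
\begin{prop}\label{prop:inversion}
There is an isomorphism $\Phi_{-S}\Phi_S\Av_x\simeq\Pi_\alpha$.
\end{prop}
\begin{proof}
Let $Q=\Gamma\times_X\Gamma\times_Y\Gamma\times_X\Gamma$, with points $(\gamma,\gamma_1,\gamma_2,\gamma')$. The projection $h:Q\to\Gamma\times\Gamma$ to $(\gamma,\gamma')$ is smooth. Put $g=S(\gamma_2)-S(\gamma_1)$ and let $\Delta_Q\subset Q$ be the small diagonal. The kernel of the left-hand side is the constructible complex
\[
\mathcal{K}=h_!\bigl(\Lambda_{\tube{\Delta_Q}}\otimes e(g/\hbar)\bigr)[2n].
\]

We first compute $\mathcal{K}$ on the open subspace $\Nf_\eta$. The model $\hat Q\times_{\hat\Gamma\times\hat\Gamma}\Nf$ is smooth over $\Nf$. On its special fibre, $\gamma_1$ and $\gamma_2$ have the same image in $X\times Y$. So the locus $\gamma_1=\gamma_2$ is open and closed there, and it contains the preimage of $\Delta_Q$. On the corresponding open and closed formal subscheme, $\gamma_1\equiv\gamma_2$ modulo $\hbar$ and $y(\gamma_1)=y(\gamma_2)$. Hence $g/\hbar$ is a function on it, with reduction $\langle\alpha(\gamma_1),v\rangle$. The preimage of $\Delta_Q$ maps isomorphically onto $\{\gamma=\gamma'\}\subset\Nf_s$. By Proposition \ref{prop:smooth},
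\[
\mathcal{K}|_{\Nf_\eta}\simeq\Lambda_\Xi\otimes e(\langle\alpha(\gamma),v\rangle)[2n],
\]
which is the kernel of $\Pi_\alpha$.

It remains to show that $\mathcal{K}$ vanishes at every $K$-point $(\gamma,\gamma')$ outside $\Nf_\eta$. This is clear if $\gamma$ and $\gamma'$ have different reductions. Otherwise let $x_0\in X(k)$ be the common reduction of $x(\gamma)$ and $x(\gamma')$. In \'etale coordinates at $x_0$, write
\[
z(x(\gamma))-z(x(\gamma'))=\delta v,\qquad|\hbar|<|\delta|<1,
\]
where $v$ is integral with reduction $\bar v\neq0$. The fibre of $\hat Q$ over $(\gamma,\gamma')$ is a smooth model. As before we may replace it by the open and closed part where $\gamma_1$ and $\gamma_2$ have the same reduction. The special fibre of this part is $x^{-1}(x_0)$. On it $\gamma_1\equiv\gamma_2$ modulo $\delta$, so $g/\delta$ is a function, with reduction $\gamma_1\mapsto\langle\alpha(\gamma_1),\bar v\rangle$. This function has no critical point, because $\alpha:x^{-1}(x_0)\to T^*_{x_0}X$ is \'etale. We conclude by Proposition \ref{prop:nonstat}, with $\epsilon=\hbar/\delta$.
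\end{proof}

\begin{thm}\label{thm:canonical}
The functor $\Phi_S$ induces an equivalence $\Dc_X(\Gamma)\simeq\Dc_Y(\Gamma)$, with inverse $\Phi_{-S}$. It commutes with \'etale restriction in $\Gamma$ and with $A_\eta\otimes-$.
\end{thm}
\begin{proof}
For $M\in\Dc_X(\Gamma)$, Proposition \ref{prop:inversion} gives natural isomorphisms
\[
\Phi_{-S}\Phi_SM\simeq\Phi_{-S}\Phi_S\Av_xM\simeq\Pi_\alpha M\simeq M.
\]
By Lemma \ref{lem:proj}(3), $\Av_y\Phi_S\simeq\Phi_S$. The same proposition, applied to $-S$, then gives
\begin{equation}\label{eq:triple}
\Phi_S\Phi_{-S}\Phi_S\simeq\Pi_\beta\Phi_S.
\end{equation}
Thus $\Phi_SM\simeq\Pi_\beta\Phi_SM$ lies in $\Dc_Y(\Gamma)$. The situation is symmetric in $X$ and $Y$, which proves the equivalence. The last assertion is Lemma \ref{lem:proj}(1).
\end{proof}

\subsection*{Comparison with algebraic integral transforms}
We now show that $\Phi_S$ does not lead far from algebraic constructible complexes.

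\begin{construction}
For $A\in D(\Gamma\times_Y\Gamma)$ and $M\in D(X_\eta)$, put
\[
J(A)M=\pr_{1!}\bigl(A_\eta\otimes\pr_2^*(e(S/\hbar)\otimes x^*M)\bigr)[n]\in D(\Gamma_\eta).
\]
If $\Delta$ is the diagonal, then $J(\Lambda_\Delta)=\Phi_Sx^*$. Let $\Theta=\Gamma\times_{T^*Y}\Gamma$. It is closed in $\Gamma\times_Y\Gamma$, and $\Delta$ is open and closed in $\Theta$.
\end{construction}

\begin{prop}\label{prop:egorov}
We have $\Pi_\beta J(A)\simeq J(A\otimes\Lambda_\Theta)$, naturally in $A$. Moreover, $\Phi_S\alpha^*\mu\simeq\Phi_Sx^*$.
\end{prop}
\begin{proof}
Let $\Nf$ be the model attached to $\beta$. The functor $\Pi_\beta J(A)$ is computed on the model of triples $(\gamma,\gamma_1,\gamma_2)$ with $(\gamma,\gamma_1)\in\Nf$ and $y(\gamma_2)=y(\gamma_1)$. Namely, $\Pi_\beta J(A)M$ is the $!$-pushforward to $\gamma$ of
\[
\Lambda_\Xi(\gamma,\gamma_1)\otimes e(\langle\beta(\gamma),v\rangle)\otimes A_\eta(\gamma_1,\gamma_2)\otimes e(S(\gamma_2)/\hbar)\otimes M(x(\gamma_2))[3n],
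\]
where $v$ is attached to $(y(\gamma),y(\gamma_1))$. Let $\gamma'$ be the unique point congruent to $\gamma_2$ with $x(\gamma')=x(\gamma_2)$ and $y(\gamma')=y(\gamma)$. Replacing $\gamma_2$ by $\gamma'$ identifies our model with $\Nf\times_{\hat\Gamma}(\hat\Gamma\times_{\hat Y}\hat\Gamma)$, which is smooth over $\hat\Gamma\times_{\hat Y}\hat\Gamma$. The function $(S(\gamma')-S(\gamma_2))/\hbar$ has reduction $\langle\beta(\gamma'),v\rangle$.

We push forward first to $(\gamma,\gamma')$, using Proposition \ref{prop:smooth}. On the special fibre $\gamma_2=\gamma'$, and the factor $\Lambda_\Xi$ imposes $\gamma_1=\gamma$. What is left is the pushforward of $e(\langle\beta(\gamma)-\beta(\gamma'),v\rangle)[2n]$ along the vector bundle of the $v$'s. This is $\Lambda_\Theta$, which proves the first assertion.

For the second one, use Lemma \ref{lem:proj}(2), Proposition \ref{prop:inversion} and \eqref{eq:triple}:
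\[
\Phi_S\alpha^*\mu\simeq\Phi_S\Pi_\alpha x^*\simeq\Phi_S\Phi_{-S}\Phi_Sx^*\simeq\Pi_\beta J(\Lambda_\Delta)\simeq J(\Lambda_\Delta).\qedhere
\]
\end{proof}

\begin{notation}
We call $S$ \emph{homogeneous} if $\gm$ acts on $X$, $Y$ and $\Gamma$, the maps $x,y$ are equivariant, and $S(t\gamma)=tS(\gamma)$. For $F\in D^b_c(X)$, let $F^\hbar$ be the pull-back of $F^{\an}$ by the action of $\hbar^{-1}\in\gm(K)$ on $X^{\an}$. If the action on $X$ is trivial, then $F^\hbar=F^{\an}$. Put
\[
\Fc_SF=y_!(e(S)\otimes x^*F)[n]\in D^b_c(Y).
\]
By homogeneity, $(\Fc_SF)^\hbar\simeq y^{\an}_!(e(S/\hbar)\otimes x^*F^\hbar)[n]$ on $Y^{\an}$.
\end{notation}

\begin{prop}\label{prop:retract}
Assume that $S$ is homogeneous, and let $F\in D^b_c(X)$.
\begin{enumerate}
\item For every open $W\subset\Gamma\times_Y\Gamma$ containing $\Delta$, the map $J(\Lambda_W)F^\hbar\to J(\Lambda_\Delta)F^\hbar$ factors through $y^*(\Fc_SF)^\hbar$.
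\item The complex $\Phi_S\alpha^*\mu(F^\hbar)$ is a direct summand of $\beta^*\mu((\Fc_SF)^\hbar)$.
\end{enumerate}
\end{prop}
\begin{proof}
(1) By base change, $y^*(\Fc_SF)^\hbar$ is the $!$-pushforward of $\pr_2^*(e(S/\hbar)\otimes x^*F^\hbar)[n]$ from $V=\Gamma_\eta\times_{Y^{\an}}\Gamma^{\an}$. The subspace $W_\eta$ is open in $V$. We claim that $\tube{\Delta}$ is closed in $V$. Choose a compactification $\Gamma\subset\bar\Gamma$, proper over $Y$. Then $V$ is contained in $(\Gamma\times_Y\bar\Gamma)_\eta$, and $\Delta$ is closed in $\Gamma\times_Y\bar\Gamma$, which proves the claim. The maps $\Lambda_{W_\eta}\to\Lambda_V\to\Lambda_{\tube{\Delta}}$ give the factorization.

(2) Take for $W$ the complement of $\Theta\setminus\Delta$, and apply $\Pi_\beta$ to the factorization. The middle term becomes $\beta^*\mu((\Fc_SF)^\hbar)$. By Proposition \ref{prop:egorov}, the composite becomes an isomorphism with target $\Phi_S\alpha^*\mu(F^\hbar)$.
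\end{proof}

\section{Compatibility with contact transformations}\label{sec:contact}

\begin{defn}
A \emph{contact transformation} from $X$ to $Y$ is a variety $U$ with an action of $\gm$, together with equivariant \'etale maps $\alpha:U\to T^*X$ and $\beta:U\to T^*Y$ which avoid the zero sections and satisfy $\alpha^*\lambda_X=\beta^*\lambda_Y$.
\end{defn}

\begin{lmm}\label{lem:transversal}
Assume that $p$ is odd. Let $z$ be \'etale coordinates vanishing at $x_0\in X(k)$, let $\xi=\sum\xi_idz_i\in T^*_{x_0}X$, and let $W\subset T_\xi(T^*X)$ be a subspace of dimension $n$. There is a quadratic form $Q$ such that the graph of $d(\sum\xi_iz_i+Q(z))$ is transversal to $W$ at $\xi$.
\end{lmm}
\begin{proof}
The tangent space of this graph is the graph of the Hessian of $Q$. Since $p\neq2$, every symmetric matrix is a Hessian. So these tangent spaces fill a dense open subset of the Lagrangian Grassmannian, which has dimension $n(n+1)/2$. The Lagrangian subspaces containing a given line form a family of dimension $n(n-1)/2$. Hence those meeting $W$ nontrivially form a closed subset of dimension at most $n-1+n(n-1)/2<n(n+1)/2$.
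\end{proof}

\begin{thm}\label{thm:B}
Assume that $p$ is odd. Let $(U,\alpha,\beta)$ be a contact transformation and $u\in U(k)$. There are an \'etale neighbourhood $\Gamma$ of $u$ and, for every \'etale $V\to\Gamma$, an equivalence $\Phi:\Dc_X(V)\to\Dc_Y(V)$, such that:
\begin{enumerate}
\item $\Phi$ commutes with \'etale restriction and with $A_\eta\otimes-$, and in particular it preserves supports in $V$;
\item $\spe_*\iHom(M,M')\simeq\spe_*\iHom(\Phi M,\Phi M')$;
\item for every $F\in D^b_c(X)$, there is $G\in D^b_c(Y)$ such that $\Phi(\alpha^*\mu F)$ is a direct summand of $\beta^*\mu G$, and symmetrically for $\Phi^{-1}$.
\end{enumerate}
In particular, $\Phi$ restricts to an equivalence $\Dc^c_X(V)\simeq\Dc^c_Y(V)$.
\end{thm}
\begin{proof}
Let $x_0\in X$ be the image of $u$. Choose coordinates $z$ vanishing at $x_0$ with $\alpha(u)=dz_n$. Let $W$ be the image under $d\alpha$ of the tangent space at $u$ to the fibre of $U\to Y$. Choose $Q$ as in Lemma \ref{lem:transversal}. Let $Z=\Ab^{n-1}\times\gm$, with coordinates $(b,t)$ and with $\gm$ acting on $t$. Let $\gm$ act trivially on $X$ and $Y$. Put
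\[
S=-t\Bigl(z_n+\sum_{i<n}b_iz_i+Q(z)\Bigr).
\]
The map $\alpha_1=-d_xS$ is equivariant. It sends $(x_0,0,1)$ to $\alpha(u)$ and is \'etale there. On the open subset $\Gamma_1\subset X\times Z$ where $\alpha_1$ is defined and \'etale, $S$ is a homogeneous generating function from $X$ to $Z$. Let $\beta_1:\Gamma_1\to T^*Z$ be the second map attached to it.

Consider $\Gamma_1\times_{T^*X}U$ and its point above $(x_0,0,1)$ and $u$. At this point, the fibres of the maps to $Z$ and to $Y$ are transversal, by the choice of $Q$. So the map to $Z\times Y$ is \'etale there. Let $\Gamma$ be the open subset where it is \'etale; it is stable under $\gm$. On $\Gamma$ we have
\[
\beta^*\lambda_Y-\beta_1^*\lambda_Z=\alpha_1^*\lambda_X-\beta_1^*\lambda_Z=-dS.
\]
Thus, on the same variety $\Gamma$, the function $S$ is a homogeneous generating function from $X$ to $Z$, and $S'=-S$ is one from $Z$ to $Y$.

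Put $\Phi=\Phi_{S'}\Phi_S$. By Theorem \ref{thm:canonical}, it is an equivalence satisfying (1). Assertion (2) follows by the Yoneda lemma, since
\[
\Hom(A,\spe_*\iHom(M,M'))\simeq\Hom(A_\eta\otimes M,M').
\]
For (3), apply Proposition \ref{prop:retract}(2) twice and take $G=\Fc_{S'}\Fc_SF$. The same argument applies to $\Phi^{-1}$.
\end{proof}

\section{Microstalks and comparison with Galois representations}\label{sec:galois}

Let $C\subset T^*X$ be an irreducible closed cone of dimension $n$, not contained in the zero section. We write $m_C(F)$ for the multiplicity of $C$ in $CC(F)$.

\subsection*{Phases}
\begin{notation}
A \emph{chart} of $C$ is a smooth connected affine variety $B$ with \'etale coordinates $b_1,\dots,b_{n-1}$, together with a map $\xi:B\to C$ such that
\[
Z=B\times\gm\to C,\qquad(b,t)\mapsto t\xi(b),
\]
is an open immersion. Let $x_b\in X$ be the foot point of $\xi(b)$. The Liouville form restricts to $\lambda_C=t\omega$ on $Z$, where $\omega=\sum\omega_idb_i$ is a $1$-form on $B$.
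\end{notation}

\begin{defn}
A \emph{phase} for this chart is a function $f$ on an open neighbourhood $\Gamma_0\subset X\times B$ of the graph of $b\mapsto x_b$, such that for all $b$:
\begin{itemize}
\item $f(x_b,b)=0$ and $-d_xf(x_b,b)=\xi(b)$;
\item the graph of $-d_xf(-,b)$ is transversal to $C$ at $\xi(b)$.
\end{itemize}
\end{defn}

If $p$ is odd, every smooth point of $C$ outside the zero section lies in a chart with a phase. Indeed, take
\[
f(x,b)=-\langle\xi(b),z(x)-z(x_b)\rangle-Q(z(x)-z(x_b)),
\]
with $Q$ given by Lemma \ref{lem:transversal} at that point, and shrink $B$. From now on we fix a chart and a phase. We make no further use of the assumption on $p$.

\begin{construction}\label{cons:N}
Let $\Gamma=\Gamma_0\times\gm\subset X\times Z$, with projections $x$ and $y$, and let $S=tf$. Let $\sigma:Z\to\Gamma$ be the section $(b,t)\mapsto(x_b,b,t)$, with image $\Sigma$. Then $\alpha\circ\sigma$ is the inclusion of $Z$ in $T^*X$. By transversality, $\alpha$ is \'etale along $\Sigma$. After shrinking $\Gamma_0$, the function $S$ is a homogeneous generating function from $X$ to $Z$. Since $S\circ\sigma=0$, the section $\beta\circ\sigma$ of $T^*Z$ is the $1$-form $\lambda_C$.

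For $F\in D^b_c(X)$ we put $N(F)=\sigma^*\Phi_S\alpha^*\mu F\in D(Z_\eta)$. By Proposition \ref{prop:egorov},
\begin{equation}\label{eq:N}
N(F)\simeq y_!\bigl(\Lambda_{\tube{\Sigma}}\otimes e(tf/\hbar)\otimes x^*F^{\an}\bigr)[n].
\end{equation}
This complex does not change if we shrink $\Gamma$ around $\Sigma$, and its formation commutes with shrinking $B$.
\end{construction}

\begin{lmm}\label{lem:kashiwara}
The functor $\sigma^*$ is fully faithful on the objects $M\in\Dc_Z(\Gamma)$ which vanish outside $\tube{\Sigma}$. For such an $M$, the complex $N=\sigma^*M$ satisfies $N\simeq\lambda_C^*\mu N$.
\end{lmm}
\begin{proof}
Put $i(N)=\Lambda_{\tube{\Sigma}}\otimes y^*N$ for $N\in D(Z_\eta)$, so that $\sigma^*i\simeq\mathrm{id}$. The subset $\tube{\Sigma}$ is closed in the generic fibre of a compactification of $\Gamma$ over $Z$. Hence $y_*i(N)\simeq y_!i(N)$. The restriction $y_!\Lambda_{\tube{\Sigma}}\to\Lambda$ along $\sigma$ is a map of constructible complexes, invertible at $K$-points by \eqref{eq:tube}. So the unit $N\to y_*i(N)$ is invertible, and $i$ is fully faithful.

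On $\Gamma\times_Z\Gamma$ we have $\Lambda_\Delta\otimes\pr_2^*\Lambda_\Sigma=\pr_1^*\Lambda_\Sigma\otimes\pr_2^*\Lambda_\Sigma$. For $M$ as in the statement, this gives $M\simeq\Av_yM\simeq i(y_!M)$. Thus $M\simeq i(N)$, and the first assertion follows. Finally, by Lemma \ref{lem:proj},
\[
M\simeq\Pi_\beta M\simeq\Lambda_{\tube{\Sigma}}\otimes\beta^*\mu N.
\]
Applying $\sigma^*$ gives the second assertion.
\end{proof}

\subsection*{The microlocal local system}
Call $F$ \emph{adapted} to the chart if $Z$ meets no irreducible component of $SS(F)$ other than $C$. Every $F$ becomes adapted after shrinking $B$.

\begin{thm}\label{thm:lisse}
Let $F,G\in D^b_c(X)$ be adapted.
\begin{enumerate}
\item $\muhom(F,G)|_Z\simeq\spe_*\iHom(N(F),N(G))$.
\item The complex $N(F)$ is locally constant of finite rank on $Z_\eta$, and $N(F)\simeq\lambda_C^*\mu N(F)$.
\item If $F$ is perverse, then $N(F)[-n]$ is a local system of rank $m_C(F)$.
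\end{enumerate}
\end{thm}
\begin{proof}
The subvariety $Z$ is open in $C'=C\cup SS(F)\cup SS(G)$, and $\alpha$ is \'etale. So $\Sigma$ is open in $\alpha^{-1}(C')$. Shrinking $\Gamma_0$, we may assume that $\alpha^{-1}(C')=\Sigma$. By Theorem \ref{thm:A}, the complexes $\alpha^*\mu F$ and $\alpha^*\mu G$ vanish outside $\tube{\Sigma}$. So do their images under $\Phi_S$.

(1) Let $A\in D(Z)$. The complex $\alpha^*\muhom(F,G)$ is supported on $\Sigma$. By Theorem \ref{thm:A}, Theorem \ref{thm:canonical} and Lemma \ref{lem:kashiwara}, we have naturally in $A$
\begin{align}
\Hom(A,\muhom(F,G)|_Z)&\simeq\Hom((\sigma_*A)_\eta\otimes\alpha^*\mu F,\ \alpha^*\mu G)\notag\\
&\simeq\Hom(A_\eta\otimes N(F),\ N(G)).\label{eq:ff}
\end{align}
We conclude by the Yoneda lemma. Note that the second isomorphism is induced by the functor $\sigma^*\Phi_S$.

(2) Put $N=N(F)$. The isomorphism $N\simeq\lambda_C^*\mu N$ is given by Lemma \ref{lem:kashiwara}. Apply Proposition \ref{prop:retract}(1) with $W=\Gamma\times_Z\Gamma$, and pull back along $\sigma$. We find that the restriction map
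\[
y_!(e(S/\hbar)\otimes x^*F^{\an})[n]\to N
\]
factors through $(\Fc_SF)^\hbar|_{Z_\eta}$. By Lemma \ref{lem:proj} and Proposition \ref{prop:egorov}, the fibre of this map is
\[
y_!\bigl((\Lambda_{\Gamma\setminus\Sigma})_\eta\otimes\Phi_Sx^*F^{\an}\bigr)\simeq y_!\bigl((\Lambda_{\Gamma\setminus\Sigma})_\eta\otimes\Phi_S\alpha^*\mu F\bigr)=0.
\]
Hence $N$ is a direct summand of the restriction to $Z_\eta$ of the analytification of a constructible complex on $Z\otimes K$.

Analytification commutes with $\iHom$. So the cone of
\[
\iHom(N,\Lambda)\otimes N\to\iHom(N,N)
\]
is a direct summand of a complex of the same kind. Its cohomology sheaves are therefore locally constant on the traces on $Z_\eta$ of finitely many algebraic strata. By Lemma \ref{lem:disc}, $N$ is locally constant of finite rank on the open subspace $\Bb_c$, for every $K$-point $c$. So the cone vanishes at all $K$-points, and thus everywhere. This says that $N$ is dualizable. A dualizable object of the derived category of a ringed topos is perfect, so $N$ is locally constant of finite rank.

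(3) The space $Z_\eta$ is connected, so it suffices to compute one stalk. Let $b\in B(k)$ and $c=(b,1)$. Put $g=f(-,b)$ and $x_0=x_b$. Let $T$ be the henselization of $\Spec k[\hbar]$ at $0$. By \eqref{eq:N} and \eqref{eq:tube},
\[
N(F)_c[-n]\simeq\Psi(F\otimes e(g/\hbar))_{x_0},
\]
where the nearby cycles are taken over $T$.

Near $x_0$, the graph of $dg$ meets $C\cup SS(F)$ only at $-\xi(b)$, where it is transversal to $C$. Hence $g$ is universally locally acyclic relative to $F$ on a punctured neighbourhood of $x_0$. The stalk at $x_0$ of the vanishing cycles is then of the form $\phi[1]$, with $\phi$ a representation (\cite[4.6]{Ill94}). The Milnor formula \cite[Theorem 5.9]{Sai17} gives $\dim\phi+\mathrm{sw}\,\phi=m_C(F)$.

Let $\mathcal{P}$ be the direct image of $F$ under the map of strict henselizations $X_{(x_0)}\to\Ab^1_{(0)}$ induced by $g$. Since the locus of non-acyclicity is quasi-finite, this local direct image commutes with base change (\cite[Proposition 6.1]{Org06}, \cite[Proposition 2.8]{Sai17}). Apply this to $\Ab^1\times T\to\Ab^1$ and use the projection formula. With $s$ the coordinate of $\Ab^1$, we get
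\[
\Psi(F\otimes e(g/\hbar))_{x_0}\simeq\Psi(\mathcal{P}\otimes e(s/\hbar))_0.
\]
There is a fibre sequence $F_{x_0}\to\mathcal{P}\to j_!\phi[1]$, where the first term is constant and $j$ is the inclusion of the generic point. The first term contributes zero. The last one contributes the local Fourier transform of $\phi$, in degree $0$, and this has dimension $\dim\phi+\mathrm{sw}\,\phi$. For both facts see \cite[1.3.1.2, 2.3.2.1, 2.4.3]{Lau87}, where the proofs apply to finite coefficients.
\end{proof}

\subsection*{The generic point}
Let $E=k(B)((1/t))$. It is the completion of $k(C)$ along the divisor at infinity, and does not depend on the chart. Representations of $G_E$ are continuous and finite-dimensional over $\Lambda$.

\begin{defn}\label{def:type}
Let $L$ be a complete algebraically closed extension of $E$. The formulas
\[
b_i\mapsto b_i+w_i/t\quad(i<n),\qquad t\mapsto t+w_n
\]
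define a continuous homomorphism $E\to L\langle w_1,\dots,w_n\rangle$ which is the inclusion at $w=0$. A representation $V$ of $G_E$ is \emph{of type $\lambda$} if its pull-back to $\Bb^n_L$ is a direct sum of copies of $e(\sum_{i<n}\omega_iw_i)$. We denote by $\Rep_\lambda(E)$ the category of these representations.
\end{defn}

The condition does not depend on $L$, and it is stable under direct summands.

\begin{rmk}
The polydisc above is the logarithmic neighbourhood of the diagonal of radius $|1/t|$. It is the one used to define the step $G^1_{E,\log}$ of the Abbes--Saito filtration and the refined Swan conductor (\cite[\S1]{Sai09}, \cite{AS11}). If $\omega=0$, being of type $\lambda$ means that all logarithmic slopes are $<1$. If $\omega\neq0$, it means that $G^{1+}_{E,\log}$ acts trivially and that $G^1_{E,\log}$ acts by the character with refined Swan conductor $\lambda_C$. Here the sign is chosen so that $e(g)$ has refined Swan conductor $dg$. The proofs below only use Definition \ref{def:type}.
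\end{rmk}

\begin{defn}
Consider the $\Oc_E$-scheme $\Gamma_0\times_B\Spec\Oc_E$. Its special fibre has the rational point $x_b$, where $b$ is the generic point of $B$. The \emph{microstalk} of $F\in D^b_c(X)$ along $C$ is the stalk of nearby cycles
\[
\mu_C(F)=\Psi\bigl(F\otimes e(tf)\bigr)_{x_b},
\]
with its action of $G_E$.
\end{defn}

\begin{defn}
Let $\Perv^\mu(C)$ be the idempotent completion of the following category. Its objects are the perverse sheaves on $X$. The morphisms from $F$ to $G$ are
\[
\varinjlim_U H^0\Hom(\mu F|_{U_\eta},\mu G|_{U_\eta}),
\]
where $U$ runs over the Zariski open subsets of $T^*X$ which meet $C$. By Theorem \ref{thm:A}, this group is $H^0(\Spec k(C),\muhom(F,G))$.
\end{defn}

\begin{thm}\label{thm:C}
The functor $\mu_C$ restricts to an exact functor $\Perv(X)\to\Rep_\lambda(E)$. For perverse sheaves $F$ and $G$:
\begin{enumerate}
\item $\dim\mu_C(F)=m_C(F)$;
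\item the stalk of $\muhom(F,G)$ at the geometric generic point of $C$ is $\Hom_{P_E}(\mu_CF,\mu_CG)$, placed in degree $0$.
\end{enumerate}
Moreover, $\mu_C$ induces an equivalence of categories $\Perv^\mu(C)\simeq\Rep_\lambda(E)$.
\end{thm}
\begin{proof}
The preimage in $Z_\eta$ of the generic point of $Z$ is the Gauss point. Let $H$ be its completed residue field, $I_H\subset G_H$ the inertia group, and $c$ the geometric point given by the completed algebraic closure $L$ of $H$. Embed $E$ in $H$ by the identity on $k(B)$ and by $t\mapsto t/\hbar$. By Lemma \ref{lem:galois}, the map $G_H\to G_E$ is surjective, and the pro-$p$ group $I_H$ maps onto $P_E$.

\emph{The stalk at the Gauss point.} By \eqref{eq:N} and base change, $N(F)_c[-n]$ is the cohomology of $F\otimes e(tf/\hbar)$ on the tube of $x_b$ over $L$. This tube and this sheaf come by base change from the completed algebraic closure of $E$. So \eqref{eq:tube} gives a $G_H$-equivariant isomorphism, natural in $F$,
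\begin{equation}\label{eq:stalk}
N(F)_c\simeq\mu_C(F)[n].
\end{equation}
We may shrink $B$ so that any given complexes are adapted. By Theorem \ref{thm:lisse}(3), $\mu_C(F)$ is concentrated in degree $0$ and has dimension $m_C(F)$ when $F$ is perverse. This proves exactness and (1). It also shows that $H^i\mu_C(F)\simeq\mu_C({}^pH^iF)$ for every $F\in D^b_c(X)$.

\emph{The type.} The polydisc $\Bb_c$ of Lemma \ref{lem:disc} is given by $b_i\mapsto b_i+\hbar w_i$ and $t\mapsto t+\hbar w_n$. It lies over the Gauss point, so it maps to $\Spec H$ and then to $\Spec E$. After the substitution $w_i\mapsto w_i/t$ for $i<n$, this is the map of Definition \ref{def:type}, and $\langle\lambda_C,w\rangle$ becomes $\sum\omega_iw_i$. By Theorem \ref{thm:lisse}(2) and Lemma \ref{lem:disc}, $N(F)|_{\Bb_c}$ is the tensor product of $e(\langle\lambda_C,w\rangle)$ with a constant complex. So $\mu_C(F)$ is of type $\lambda$.

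\emph{Morphisms.} Let $\mathcal{H}$ be the local system $\iHom(N(F),N(G))$ on $Z_\eta$. By continuity of \'etale cohomology (\cite[2.4.4]{Hub96}), the stalk of $\spe_*\mathcal{H}$ at the geometric generic point of $Z$ is $R\Gamma(I_H,\mathcal{H}_c)$. Since $I_H$ is pro-$p$ with image $P_E$, Theorem \ref{thm:lisse}(1) and \eqref{eq:stalk} give (2).

Now take $A=\Lambda_{Z'}$ in \eqref{eq:ff}, with $Z'\subset Z$ dense open, and pass to the limit over $Z'$. We see that the functor $\mu F\mapsto(\sigma^*\Phi_S\alpha^*\mu F)_c$ identifies the morphisms from $F$ to $G$ in $\Perv^\mu(C)$ with
\[
\varinjlim_{Z'}H^0(Z'_\eta,\mathcal{H})=\Hom_{G_H}(\mu_CF,\mu_CG)=\Hom_{G_E}(\mu_CF,\mu_CG).
\]
Hence $\mu_C$ induces a fully faithful functor $\Perv^\mu(C)\to\Rep_\lambda(E)$.

\emph{Essential surjectivity.} Let $V\in\Rep_\lambda(E)$. The group $G_E$ is a decomposition group of the absolute Galois group of $k(C)$. So $V$ is a representation of a decomposition group in some finite Galois extension of $k(C)$. Induce it to the full Galois group, spread it out to a local system on a dense open subset of $Z$, and extend by zero. We get a constructible sheaf $\Vc$ on $Z$ whose restriction to $\Spec E$ has $V$ as a direct summand. Put $F=\Fc_{-S}\Vc\in D^b_c(X)$.

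By Proposition \ref{prop:retract}(2), applied to $-S$, the complex $\Phi_{-S}\beta^*\mu(\Vc^\hbar)$ is a direct summand of $\alpha^*\mu F$. Apply $\sigma^*\Phi_S$ and Theorem \ref{thm:canonical}. We find that $\lambda_C^*\mu(\Vc^\hbar)$ is a direct summand of $N(F)$. Its stalk at $c$ is
\[
R\Gamma_c\bigl(\Bb_c,\ e(-\langle\lambda_C,w\rangle)\otimes\Vc^\hbar\bigr)[2n].
\]
The polydisc $\Bb_c$, its centre and its map to $\Spec E$ are defined over $H$. On it, $\Vc^\hbar$ is the pull-back of $\Vc|_{\Spec E}$, so it has the pull-back of $V$ as a direct summand. Since $V$ is of type $\lambda$, the sheaf $e(-\langle\lambda_C,w\rangle)\otimes V$ is constant over $L$, with fibre $V$ at the centre. Its contribution to the stalk is therefore $V$, in degree $0$, as a representation of $G_H$.

By \eqref{eq:stalk}, $V$ is a direct summand of $\mu_C({}^pH^nF)$ as a representation of $G_H$. Since $G_H\to G_E$ is surjective, the same holds for $G_E$. As $\Perv^\mu(C)$ is idempotent complete, $V$ lies in the essential image.
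\end{proof}

Over the complex numbers, the rank of $\muhom(F,G)$ along $C$ is the product of the two multiplicities. Theorem \ref{thm:C} gives the exact replacement of this formula.

\begin{cor}\label{cor:rank}
Assume that $p$ is odd, and let $F,G$ be perverse sheaves with $m_C(F)m_C(G)\neq0$. The generic rank of $\muhom(F,G)$ along $C$ is
\[
\dim\Hom_{P_E}(\mu_CF,\mu_CG)\le m_C(F)\,m_C(G).
\]
Equality holds if and only if $P_E$ acts on both microstalks by scalars, through the same character.
\end{cor}

\appendix
\section{}\label{app}

We keep the notation of the proof of Theorem \ref{thm:C}. The following lemma is a form of Verdier's observation \cite{Ver83} that equivariance under $\gm$ forces tameness.

\begin{lmm}\label{lem:galois}
The group $I_H$ is pro-$p$ and maps onto $P_E$. The map $G_H\to G_E$ is surjective.
\end{lmm}
\begin{proof}
Put $\kappa=k(B)$, $\pi=\hbar/t$ and $K_0=k((\hbar))$. Inside $H$ we have $E=\kappa((\pi))$, and both $E$ and $K_0$ are contained in
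\[
E_1=\kappa(t)((\pi))=\kappa(t)((\hbar)).
\]
We use the superscripts $\mathrm{sep}$ and $\mathrm{tm}$ for separable closures and maximal tame extensions. The field $E_1$ has ramification index one and regular residue extension over both $E$ and $K_0$. Hence $P_{E_1}$ surjects onto both $P_E$ and $P_{K_0}$. The field $H$ is the completion of the compositum of $E_1$ with an algebraic closure of $K_0$. Therefore
\[
G_H=\ker(G_{E_1}\to G_{K_0}),\qquad I_H=\ker(P_{E_1}\to P_{K_0}).
\]
In particular, $I_H$ is pro-$p$ and maps into $P_E$.

Suppose that it does not map onto $P_E$. As $P_E$ is pro-$p$, some nonzero character $P_E\to\mathbb{Z}/p$ vanishes on the image of $I_H$. Its pull-back $\chi\in H^1(E_1^{\mathrm{tm}},\mathbb{Z}/p)$ is nonzero, and comes from both $E^{\mathrm{tm}}$ and $K_0^{\mathrm{tm}}$. So $\chi$ is the Artin--Schreier class of an element $g\in K_0^{\mathrm{tm}}$. We may take $g$ with leading term $c_0\hbar^{-r}$, where $c_0\in k^\times$ and $r>0$ is a unit of $\mathbb{Z}_{(p)}$.

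Choose $a\in k^\times$ whose order does not divide the numerator of $r$. Let $\tau$ be the continuous automorphism of $E_1$ over $E$ with $\tau(t)=at$, so that $\tau(\hbar)=a\hbar$. Extend it to an automorphism of $E_1^{\mathrm{tm}}$ over $E^{\mathrm{tm}}$. It fixes $\chi$, so $\tau(g)-g=h^p-h$ for some $h\in E_1^{\mathrm{tm}}$. By the choice of $a$, the left-hand side has valuation $-r$. This is impossible, because $-r$ is negative and is not divisible by $p$ in the value group $\mathbb{Z}_{(p)}$ of $E_1^{\mathrm{tm}}$. Hence $I_H$ maps onto $P_E$.

Finally, $E^{\mathrm{tm}}$ is generated over $E$ by $\kappa^{\mathrm{sep}}$ and the elements $\pi^{1/m}=\hbar^{1/m}t^{-1/m}$ with $p\nmid m$. The group $G_H$ fixes the $\hbar^{1/m}$, and it acts on $\kappa^{\mathrm{sep}}$ and the $t^{1/m}$ through its quotient $G_{\kappa(t)}$. So it surjects onto $\mathrm{Gal}(E^{\mathrm{tm}}/E)=G_E/P_E$, and therefore onto $G_E$.
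\end{proof}

\end{document}
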